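# The sharp Schinzel–Zassenhaus bound outside finitely many families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\theta=1.3247\ldots$ be the real root of $x^3-x-1$. Boyd's sharp form of the Schinzel–Zassenhaus conjecture says that an algebraic integer of degree $d$, not zero or a root of unity, has a conjugate of modulus at least $\theta^{3/(2d)}$. We prove this for all reciprocal algebraic integers, and for all algebraic integers that have no power of degree below $2000$. This reduces the conjecture to finitely many polynomials and determines the smallest house exactly for a set of degrees of positive density. For all the algebraic integers in question we also replace Dimitrov's bound $2^{1/(4d)}$ by $1.45^{1/d}$.

## 1. Introduction

Throughout, $\alpha$ is a nonzero algebraic integer that is not a root of unity. It has degree $d$ and conjugates $\alpha_1,\dots,\alpha_d$. Its *house* is $H(\alpha)=\max_j|\alpha_j|$, and we put
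$$\mathcal R(\alpha)=H(\alpha)^d,\qquad D(\alpha)=\min_{n\ge1}\deg\alpha^n .$$
We call $\alpha$ *reciprocal* if it is conjugate to $1/\alpha$.

Schinzel and Zassenhaus [SZ] conjectured that $\inf\mathcal R(\alpha)>1$. Cassels' inequality for $\prod|1-\bar z_jz_k|$, recently proved in full generality by Ounaïes [O], was devised for this problem [C]. The conjectured sharp form, due to Boyd [Bo] and based on an example of Smyth, is
$$\mathcal R(\alpha)\ge\theta^{3/2}=1.52470\ldots,\tag{1}$$
with equality for the roots of $x^{3n}+x^{2n}-1$. Boyd also conjectured that the smallest house in each degree is attained only by nonreciprocal numbers.

The best previous results are the following.

- Dimitrov [Di] proved the Schinzel–Zassenhaus conjecture, with $\mathcal R(\alpha)\ge2^{1/4}=1.189\ldots$.
- For nonreciprocal $\alpha$, after work of Breusch [Br] and Cassels [C], Smyth [S] proved
$$M(\alpha):=\prod_j\max(1,|\alpha_j|)\ge\theta.\tag{2}$$
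Hence $\mathcal R(\alpha)\ge\theta$. Dubickas [Dk] improved this to $e^{0.3096}=1.362\ldots$ for large $d$.
- For reciprocal $\alpha$ with no conjugate on the unit circle, Pritsker [P] proved $\mathcal R(\alpha)\ge(1+\sqrt2)^{1/2}=1.553\ldots$.
- Rhin and Wu [RW] computed the smallest house for each $d\le28$.

**Theorem 1.**

(a) Every $\alpha$ satisfies $\mathcal R(\alpha)\ge1.45$.

(b) If $\alpha$ is reciprocal, then $\mathcal R(\alpha)>1.555>\theta^{3/2}$.

(c) If $D(\alpha)\ge2000$, then $\mathcal R(\alpha)\ge1.525>\theta^{3/2}$.

The polynomials $x^{3n}+x^{2n}-1$ show that $D(\alpha)$ cannot be replaced by $d$ in (c).

**Corollary 2.**

(i) If $d=3n$ and $n$ has no prime factor below $2000$, then the smallest house in degree $d$ is exactly $\theta^{3/(2d)}$.

(ii) If $3\mid d$, every $\alpha$ of smallest house in degree $d$ is nonreciprocal.

(iii) $\mathcal R$ takes only finitely many values below $1.525$. The optimal constant $\inf\mathcal R$ lies in $[1.45,\theta^{3/2}]$ and is attained by a nonreciprocal unit of degree less than $2000$.

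To my knowledge, the smallest house was previously known in only finitely many degrees. We do not prove (1) in full. What remains is a finite check of nonreciprocal units of degree below $2000$, which is far beyond existing computations.

Part (b) combines Dimitrov's arithmetic construction with a new capacity inequality for hedgehogs whose spikes have unequal lengths. For (a) and (c), we use Cassels' product to show that a small house forces a certain power $\alpha^k$ to have large trace. We then show that either this trace is larger still, or the conjugates of $\alpha^k$ cluster. Both alternatives make the discriminant of $\alpha^k$ too small. The arithmetic results we quote are (2) and the two statements at the start of §3.2.

## 2. Reduction and proof of the corollary

If $\alpha$ is not a unit, then $\mathcal R(\alpha)\ge|N(\alpha)|\ge2$. So only units matter. The following norm argument is standard in work on Lehmer's problem.

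**Lemma 3.** The number $D=D(\alpha)$ divides $d$. There are an integer $e\ge1$ and a root of unity $\zeta$ such that $\beta=\zeta\alpha^e$ satisfies $\mathcal R(\beta)=\mathcal R(\alpha)$ and $\deg\beta^j=D$ for all $j\ge1$.

*Proof.* Choose $n$ so that $L=\mathbb Q(\alpha^n)$ has degree $D$, and let $e=[\mathbb Q(\alpha):L]=d/D$. Then $\beta=N_{\mathbb Q(\alpha)/L}(\alpha)$ equals $\zeta\alpha^e$ with $\zeta^n=1$. Each $\beta^j$ lies in $L$ and has $\alpha^{ejn}$ as a power, so it has degree $D$. Finally, $H(\beta)^D=H(\alpha)^{eD}$. ∎

*Proof of Corollary 2, given Theorem 1.* The roots of $x^{3n}+x^{2n}-1$ have modulus $\theta^{1/(2n)}$ or $\theta^{-1/n}$, so none is reciprocal. The polynomial has Mahler measure $\theta$, so it is irreducible by (2). Thus the value $\mathcal R=\theta^{3/2}$ occurs in every degree $3n$, and (ii) follows from (b).

In (i), $D(\alpha)$ is $1$, $3$, or at least $2000$. If $D=1$, then $\mathcal R(\beta)\ge2$. If $D=3$ and $\beta$ is a unit, then $\beta$ is nonreciprocal and has at most two conjugates outside the unit circle, so $H(\beta)^2\ge\theta$. If $D\ge2000$, use (c).

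Part (iii) follows from Theorem 1 and Lemma 3, because there are only finitely many algebraic integers of bounded degree and house. ∎

## 3. The reciprocal case

### 3.1. Hedgehogs with unequal spikes

**Proposition 4.** Let $K=\bigcup_{j=1}^n[0,a_j]\subset\mathbb C$ with $0<|a_j|\le1$. For every real $N\ge1$, the logarithmic capacity of $K$ satisfies
$$\log\operatorname{cap}K\le-\frac{\log16}{N}+\frac2{N^2}\sum_{j=1}^n\log(1+|a_j|^N).$$

Taking $|a_j|=1$ and $N=n$ recovers Dubinin's sharp bound $\operatorname{cap}K\le4^{-1/n}$. The test function below is modelled on his dissymmetrization method [Dn, §4.4].

*Proof.* By scaling and continuity we may assume that all $|a_j|<1$.

Fix $0<\ell<1$. In the $w$-plane let $V=\operatorname{arsinh}|w|$, and let $G$ be the Green function of the complement of $[-1/\ell,\ell]$ with pole at infinity. Thus
$$\cosh G=\frac{|w-\ell|+|w+1/\ell|}{\ell+1/\ell},\qquad|\nabla G|^2=\frac1{|w-\ell|\,|w+1/\ell|}.$$
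In the coordinate $u=(w-\ell)/(1+\ell w)$,
$$\cosh G=\frac{1+\ell|u|}{|1-\ell u|},\qquad\cosh V=\frac{\sqrt{(1+\ell^2)(1+|u|^2)}}{|1-\ell u|}.$$
So $G=V$ on the boundary of $\Omega=\{|u|<\ell\}$. In the $w$-plane, $\Omega$ is the disc with diameter $(0,2\ell/(1-\ell^2))$. On $\Omega$ we have
$$(|\nabla G|^2-|\nabla V|^2)\,dA(w)=\Big(\frac\ell{|u|}-\frac{1+\ell^2}{1+|u|^2}\Big)\frac{dA(u)}{|1-\ell u|^2}\ \ge0 .$$
Integration in polar coordinates gives
$$\frac1{2\pi}\int_\Omega(|\nabla G|^2-|\nabla V|^2)\,dA=\int_0^\ell\frac{(\ell-s)\,ds}{(1+s^2)(1+\ell s)}=\frac12\log(1+\ell^2).\tag{3}$$

Put $\sigma=N/2$ and $V_0(z)=\operatorname{arsinh}(|z|^\sigma)$. The map $w=(z|a_j|/a_j)^\sigma$ takes the sector $|\arg(z/a_j)|<\pi/N$ conformally onto the right half-plane. Take $\ell=|a_j|^\sigma$, and define $U_j=G(w)$ on the preimage of $\Omega$ and $U_j=V_0$ elsewhere.

Each $U_j$ is continuous and nonnegative, lies in $W^{1,2}_{\rm loc}$, and vanishes on $[0,a_j]$. Hence $U=\min_jU_j$ vanishes on $K$ and equals $V_0$ near infinity. Since $|\nabla U_j|\ge|\nabla V_0|$, almost everywhere
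$$|\nabla U|^2\le|\nabla V_0|^2+\sum_j(|\nabla U_j|^2-|\nabla V_0|^2).$$
By (3) and conformal invariance,
$$\frac1{2\pi}\int_{|z|<T}|\nabla U|^2\,dA\le\frac\sigma2\log(1+T^{2\sigma})+\frac12\sum_j\log(1+|a_j|^N).$$
By Dirichlet's principle for the condenser $(K,\{|z|\ge T\})$, the left side is at least
$$\frac{(\operatorname{arsinh}T^\sigma)^2}{\log T-\log\operatorname{cap}K+o(1)}=\sigma^2\log T+2\sigma\log2+\sigma^2\log\operatorname{cap}K+o(1).$$
Let $T\to\infty$. ∎

### 3.2. Proof of Theorem 1(b)

Dimitrov [Di, Proposition 2.2] proved that
$$\Big(\prod_j(1-\alpha_j^2/z)(1-\alpha_j^4/z)\Big)^{1/2}\in\mathbb Z[[1/z]].\tag{4}$$
Pólya's theorem (see [Di, §4]) says that a series in $\mathbb Z[[1/z]]$ is rational if it continues analytically to the connected complement of a compact set of capacity less than $1$.

Let $\alpha$ be reciprocal. If $\deg\alpha^2=d/2$, replace $\alpha$ by $\alpha^2$; this preserves reciprocity and $\mathcal R$. So we may assume that the $\alpha_j^2$ are distinct. If (4) were rational, $\alpha^2$ and $\alpha^4$ would be conjugate. Then $H(\alpha)=1$, contrary to Kronecker's theorem. The function (4) continues analytically to the complement of
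$$K=\bigcup_j\big([0,\alpha_j^2]\cup[0,\alpha_j^4]\big),$$
which is simply connected in the sphere. Hence $\operatorname{cap}K\ge1$.

Suppose that $H(\alpha)\le\rho$, where $\rho^d=1.555$. Let $h\le d/2$ be the number of conjugates outside the unit circle. A conjugate $\alpha_j$ inside the circle lies on the same ray as the conjugate $1/\bar\alpha_j$, so its spikes are redundant. Thus $\rho^{-4}K$ is a union of $h$ spikes of length at most $1$, $h$ spikes of length at most $\rho^{-2}$, and $4(d/2-h)$ spikes of length $\rho^{-4}$.

Take $N=7d/8$ and $x=\rho^{-2N}=0.46181\ldots$. Since $(1+x^2)^4<2+2x$, Proposition 4 gives
$$d\log\operatorname{cap}K\le4\log1.555-\tfrac87\log16+\tfrac{64}{49}\log(2+2x)<1.7660-3.1686+1.4013<0 .$$
This is a contradiction. ∎

## 4. Nonreciprocal units: a power with large trace

Fix $R\in\{1.45,\ 1.525\}$, and suppose that $\alpha$ is a nonreciprocal unit with $\mathcal R(\alpha)<R$. Put
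$$c=\log R,\quad\lambda=1/R,\quad\rho=R^{1/d},\quad z_j=\alpha_j/\rho,\quad s_n=\sum_jz_j^n\in\mathbb R .$$
Then $|z_j|<1$, $\prod|z_j|=\lambda$, and $\alpha_i\bar\alpha_j\ne1$ for all $i,j$. We write $[F]_n$ for the coefficient of $z^n$ in $F$. We repeatedly use
$$|1-\xi|\le\sqrt s\,|1-\xi/s|\qquad(s>1,\ |\xi|^2\le s),\tag{5}$$
which follows from $|s-\xi|^2-s|1-\xi|^2=(s-1)(s-|\xi|^2)$.

Let $A(z)=\prod(1-\alpha_jz)$ and $\tilde A(z)=\prod(1-z/\alpha_j)$. These are distinct polynomials in $\mathbb Z[z]$. Following Salem, Siegel and Smyth, consider
$$f=\tilde A/A=1+az^k+\cdots\in\mathbb Z[[z]],\qquad a\ne0 .$$
This defines $k\ge1$. Put
$$t=k/d,\qquad\tau=\rho^k=e^{ct},\qquad m=|s_k|/d .$$

Let $r\ge1$ be the number of conjugates in the open unit disc. On the unit circle $|A|=|\tilde A|\ne0$. By Rouché's theorem, $\tilde A-\varepsilon A$ has $r$ zeros in the disc for $0<\varepsilon<1$. Letting $\varepsilon\to1$ gives $k\le r$. Also $\theta\le M(\alpha)<\rho^{d-r}$. Therefore
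$$t\le\frac rd<1-\frac{\log\theta}c<\begin{cases}0.244&(R=1.45),\\0.334&(R=1.525).\end{cases}\tag{6}$$

**Lemma 5.** We have $\sum_{n\ge1}s_n^2\rho^{-4n}/n\le bd$, where $b=0.469$ if $R=1.45$, and $b=0.74(1-0.9t)$ if $R=1.525$.

*Proof.* The sum equals $-\sum_{i,j}\log|1-\rho^{-6}\alpha_i\bar\alpha_j|$. We compare it with the product $\prod_{i,j}(1-\alpha_i\bar\alpha_j)$ of Breusch and Cassels, which is a nonzero integer.

For $i\ne j$, apply (5) with $s=\rho^6$. For $i=j$, write $|\alpha_j|=\rho^{x_j}$, so that $0\ne x_j<1$ and $\sum x_j=0$. Then
$$\frac{\rho^3\,(1-\rho^{-6}|\alpha_j|^2)}{|1-|\alpha_j|^2|}=\frac{\sinh((3-x_j)\log\rho)}{\sinh(|x_j|\log\rho)}\ge\frac{3-x_j}{|x_j|}.$$
So the sum is at most $3cd-\sum_j\log((3-x_j)/|x_j|)$.

Each of the $d-r$ positive $x_j$ contributes at least $\log2$ to the last sum. The negative ones have $\sum|x_j|\le d-r$, so by convexity they contribute at least $r\log(1+3r/(d-r))$ in total. Hence
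$$\frac1d\sum_n\frac{s_n^2\rho^{-4n}}n\le3c-\log2-\varphi(r/d),$$
where
$$\varphi(u)=ug(u),\qquad g(u)=\log\frac{1+2u}{2-2u}.$$
We have $g(1/4)=0$, and on $[0,1/2]$ we have $8/3\le g'\le3$ and $g''\ge-4$. It follows that $\varphi\ge-3/64$ there, which gives the first value of $b$. It also follows that $\varphi$ is convex, so $\varphi(r/d)\ge\frac23(r/d-\frac14)\ge\frac23(t-\frac14)$. This gives the second value. ∎

Next consider the finite Blaschke product
$$B(z)=\lambda\prod_j\frac{1-z/z_j}{1-\bar z_jz}=\lambda f(\rho z)\,e^{v(z)},\tag{7}$$
where
$$v(z)=\log\frac{A(\rho z)}{A(z/\rho)}=\sum_{n\ge1}v_nz^n,\qquad v_n=-\frac{s_n(\rho^{2n}-1)}n .$$
The coefficients of $B$ are real. Define $y$, and choose the sign in $w=\pm z^k$, so that the term of degree $k$ in $B$ is
$$-(1-\lambda^2)(1-y)\,w,\qquad y\le1 .$$
In the Hardy space $H^2$ we have $\|(1-\lambda w)B\|^2=1+\lambda^2$. The coefficients of $1$ and $w$ in $(1-\lambda w)B$ are $\lambda$ and $-1+(1-\lambda^2)y$. Hence $0\le y\le1$.

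Put $\Delta=R-1/R$, $\chi=(R-1-c)/c<1/4$, and $S(x)=\sinh(x)/x$.

**Lemma 6.**
$$\frac{1-\Delta(1-y)/\tau}{2c\,S(ct)}\le m+\chi\Big(t\tau^2b-\frac{m^2}{\tau^2}\Big).\tag{8}$$

*Proof.* By (7), $[B]_k/\lambda=a\tau+[e^v]_k$. Since $|a|\ge1$,
$$\tau-\Delta(1-y)\le|[e^v]_k|.\tag{9}$$
Write $e^v=1+v+vh$, where $h=v\,\psi(v)=\sum_{n\ge1}h_nz^n$ and $\psi(x)=\int_0^1(1-s)e^{sx}\,ds$.

The function $v$ is holomorphic on $|z|\le\rho^{-2}$. There $\operatorname{Re}v\le c$, by (5) with $s=\rho^2$, and so $|\psi(v)|\le\psi(c)=\chi/c$. We now use Rogosinski's truncation argument. The coefficients $h_1,\dots,h_N$ agree with those of $\psi(v)\sum_{n\le N}v_nz^n$, so Parseval's identity gives
$$\sum_{n\le N}|h_n|^2\rho^{-4n}\le\psi(c)^2\sum_{n\le N}v_n^2\rho^{-4n}\qquad\text{for every }N.$$
The weights $\omega_n=n/(\rho^{2n}-1)^2$ decrease. By partial summation,
$$\sum_{n<k}\omega_n|h_n|^2\rho^{-4n}\le\psi(c)^2W,\qquad\text{where } W=\sum_{n<k}\omega_nv_n^2\rho^{-4n}.$$
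By Lemma 5,
$$W=\sum_{n<k}\frac{s_n^2\rho^{-4n}}n\le d\Big(b-\frac{m^2}{t\tau^4}\Big).$$

Put $\varepsilon=c/d$. The function $\log S$ is convex and vanishes at $0$, so $S(x)S(x')\le S(x+x')$ for $x,x'\ge0$. For $0<n<k$ this gives
$$(\omega_n\omega_{k-n})^{-1/2}=4\tau\varepsilon^2\sqrt{n(k-n)}\,S(n\varepsilon)S((k-n)\varepsilon)\le2\tau\varepsilon^2kS(k\varepsilon)=\varepsilon(\tau^2-1).$$
By Cauchy–Schwarz, $|[vh]_k|\le\varepsilon(\tau^2-1)\tau^2\psi(c)W$. Also $|v_k|=m(\tau^2-1)/t$. Insert these in (9) and multiply by $t/(\tau^2-1)=1/(2c\tau S(ct))$. ∎

*Proof of Theorem 1(a).* By (b), it suffices to obtain a contradiction when $R=1.45$. Lemma 5 gives $m\le m_*:=\tau^2\sqrt{0.469\,t}<1$. The right side of (8) equals $m+\chi(m_*^2-m^2)/\tau^2$, which is at most $m_*$. Thus
$$\frac{1-\Delta/\tau}{2c\,S(ct)}\le\tau^2\sqrt{0.469\,t}.$$
The ratio of the left side to the right side decreases on $0<t\le0.244$, because the logarithmic derivative of $1-\Delta/\tau$ is at most $c\Delta/(1-\Delta)<1.2<1/(2t)$. At $t=0.244$ the left side exceeds $0.410$ and the right side is below $0.406$. This contradicts (6). ∎

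From now on $R=1.525$, so that
$$c=0.421994\ldots,\quad\lambda=0.655737\ldots,\quad\Delta=0.869262\ldots,\quad0.244<\chi<0.2441 .$$

**Lemma 7.** $m\ge\mu:=0.16+0.24t+0.95y$.

*Proof.* Recall that $t\le0.334$. Using $e^{-x}\le1-x+x^2/2$ and $1/S(x)\ge1-x^2/6$, we find that the left side of (8) is at least
$$0.1549+0.4346t-0.101t^2+0.89y.\tag{10}$$
The right side of (8) increases with $m\in[0,2]$. It therefore suffices to show that its value at $m=\mu$ is less than (10).

Since $\tau^2\le e^{0.9t}$ and $e^x(1-x)\le1-x^2/2$ for $x\ge0$,
$$\chi t\tau^2b\le0.1807t-0.072t^3 .$$
Since $\tau^2\le1+t$ in our range,
$$\chi\mu^2/\tau^2\ge0.244\,\big(0.0256(1+2t)+0.304y\big)\ge0.0062+0.0124t+0.074y .$$
So the value at $m=\mu$ is at most $0.1538+0.4083t-0.072t^3+0.876y$. The quantity (10) exceeds this by at least
$$0.0011+0.0263t-0.101t^2+0.072t^3 .$$
This cubic is concave on $[0,0.334]$ and positive at both endpoints. ∎

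## 5. Clustering

Put $u_j=z_j^k$, and assume that the $u_j$ are distinct. Let $\varrho(z,z')=|z-z'|/|1-z\overline{z'}|$ be the pseudohyperbolic distance. When $y$ is small, $B$ is close to $(\lambda-w)/(1-\lambda w)$, whose $k$ zeros all have the same $k$th power. The next lemma quantifies the resulting clustering of the $u_j$. Define
$$\gamma(\delta)=-\tfrac12\log(2\delta-\delta^2),\qquad\Gamma(y)=\gamma\big(\min(1,\ 0.0573+3.575y)\big).$$
The function $\gamma$ is convex and decreasing on $(0,1]$, and $0\le\Gamma\le1.1$.

**Lemma 8.** $\displaystyle\sum_{i\ne j}\log\varrho(u_i,u_j)\le k-k(k-1)\Gamma(y)$.

*Proof.* This is trivial for $k=1$, so let $k\ge2$. Let $\mathcal K\subset H^2$ be the span of the kernels $1/(1-\bar z_jz)$. As in [O], we exploit the orthogonality of these kernels to $B$. More precisely, the functions $z^nB$, $n\ge0$, form an orthonormal basis of $\mathcal K^\perp$. We write $P_X$ for the orthogonal projection onto a subspace $X$.

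*Step 1: $\mathcal K$ nearly contains a rotation-invariant space.* Every $F\in H^2$ has a unique orthogonal decomposition $F=\sum_{i=0}^{k-1}z^iF_i(w)$. Let $E_0$ be the span of the orthonormal functions
$$e_j=\frac{\sqrt3}2\,\frac{z^j}{1-w/2},\qquad0\le j<k .$$
Then $\langle F,e_j\rangle=\frac{\sqrt3}2F_j(1/2)$.

The $j$th component of $z^nB$ is $\pm w^pB_i(w)$, where $i+n=j+pk$ and $p\ge0$. As $n$ varies, each pair $(i,p)$ occurs at most once. Summing over $p$ gives
$$1-\|P_{\mathcal K}e_j\|^2=\sum_{n\ge0}|\langle z^nB,e_j\rangle|^2\le\delta:=\sum_{i=0}^{k-1}|B_i(1/2)|^2 .$$

Put $y'=(1-\lambda^2)y$, and write $(1-\lambda w)B_0(w)=\lambda-(1-y')w+w^2Q(w)$. From $\|(1-\lambda w)B\|^2=1+\lambda^2$ we get
$$\|Q\|^2+\sum_{i\ge1}\|(1-\lambda w)B_i\|^2=2y'-y'^2 .$$
Evaluate at $w=1/2$, using $|F(1/2)|^2\le\frac43\|F\|^2$ and $|x+x'/4|^2\le\frac{16}{15}|x|^2+|x'|^2$. This yields
$$(1-\lambda/2)^2\,\delta\le\tfrac{16}{15}\big(\lambda-\tfrac12+\tfrac{y'}2\big)^2+\tfrac43(2y'-y'^2).$$
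The coefficient of $y'^2$ is negative. Dropping that term gives $\delta\le0.0573+3.575y$. Hence the number $\eta=k^{-1}\operatorname{tr}(P_{\mathcal K}P_{E_0})\ge\max(0,1-\delta)$ satisfies
$$1-\eta^2\le e^{-2\Gamma(y)}.\tag{11}$$

*Step 2: angles between $\mathcal K$ and its rotations.* Since $k\le d$, we can choose a $k$-dimensional subspace $E$ of $\mathcal K$ containing $P_{\mathcal K}E_0$. Then $\operatorname{tr}(P_EP_{E_0})=k\eta$.

For $\zeta^k=1$, let $\mathcal K_\zeta$ and $E_\zeta$ be the images of $\mathcal K$ and $E$ under $F(z)\mapsto F(\bar\zeta z)$. These rotations preserve $E_0$. Put
$$x_\zeta=1-k^{-1}\operatorname{tr}(P_EP_{E_\zeta})\ge0,\qquad\bar P=k^{-1}\sum_\zeta P_{E_\zeta}.$$
We have $\operatorname{tr}(\bar PP_{E_0})=k\eta$. By Cauchy–Schwarz, $\operatorname{tr}(P_E\bar P)=\operatorname{tr}(\bar P^2)\ge k\eta^2$. Thus $\sum_\zeta x_\zeta\le k(1-\eta^2)$. By the AM–GM inequality and (11),
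$$\prod_{\zeta\ne1}x_\zeta\le\Big(\frac{k(1-\eta^2)}{k-1}\Big)^{k-1}\le e^{1-2(k-1)\Gamma(y)}.\tag{12}$$

By Cauchy's determinant formula, the kernels at points $a_i$ of the disc have Gram determinant
$$\prod_{i<j}\varrho(a_i,a_j)^2\Big/\prod_i(1-|a_i|^2).$$
For $\zeta\ne1$, apply this to the points $z_i$, to the points $\zeta z_i$, and to their union. Taking a Schur complement gives
$$\prod_{i,j}\varrho(z_i,\zeta z_j)^2=\det T_\zeta,$$
where $T_\zeta$ is the compression of $I-P_{\mathcal K_\zeta}$ to $\mathcal K$.

Since $0\le T_\zeta\le I$, its determinant is at most that of its compression to $E$. That compression has trace at most $kx_\zeta$, because $P_{\mathcal K_\zeta}\ge P_{E_\zeta}$. Hence $\det T_\zeta\le x_\zeta^k$. By (12),
$$\sum_{\zeta\ne1}\sum_{i,j}\log\varrho(z_i,\zeta z_j)\le\frac k2-k(k-1)\Gamma(y).\tag{13}$$

*Step 3: removing the diagonal.* For $i\ne j$,
$$\varrho(u_i,u_j)=\prod_\zeta\varrho(z_i,\zeta z_j)\le\prod_{\zeta\ne1}\varrho(z_i,\zeta z_j).$$
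For the diagonal terms,
$$\prod_{\zeta\ne1}\varrho(z,\zeta z)=\frac{k|z|^{k-1}(1-|z|^2)}{1-|z|^{2k}}\ge|z|^{k-1}.$$
So the terms with $i=j$ in (13) sum to at least $-(k-1)c$. Since $c<1/2$, the lemma follows. ∎

## 6. Proof of Theorem 1(c)

Suppose that (c) fails. By Lemma 3 and (b), we may assume that $\alpha$ is a nonreciprocal unit with $\mathcal R(\alpha)<1.525$, and that all its powers have degree $d\ge2000$. Then §§4 and 5 apply.

Choose a sign and redefine $u_j=\pm z_j^k$ so that the real numbers $m_n=d^{-1}\sum_ju_j^n$ satisfy $m_1=m$. This does not affect Lemma 8. The numbers $\tau u_j$ are the $d$ distinct conjugates of $\pm\alpha^k$.

**The discriminant.** The discriminant of $\alpha^k$ is a nonzero integer, so
$$0\le d^2ct+\sum_{i\ne j}\log|1-u_i\bar u_j|+\sum_{i\ne j}\log\varrho(u_i,u_j).$$
Put $q=0.999$. By (5) with $s=1/q$,
$$\sum_{i\ne j}\log|1-u_i\bar u_j|\le\frac{d^2}2\log\frac1q+d\log\frac1{1-q}-d^2\sum_{n\ge1}\frac{q^nm_n^2}n .$$
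Combining this with Lemma 8 and $\Gamma\le1.1$ gives
$$\sum_{n\ge1}\frac{q^nm_n^2}n+t^2\Gamma(y)-ct\le\frac12\log\frac1q+\frac{\log1000+2.1t}d<0.0044 .\tag{14}$$

If $t\le0.05$, Lemma 7 shows that the left side is at least $0.999\cdot0.16^2-0.0211>0.0044$. So we may assume $0.05\le t\le0.334$. In particular $q\tau^2>1$.

**One more norm.** The product $\prod_j(1-\tau u_j)$ is also a nonzero integer. By (5) with $s=\tau^2$, this gives
$$\sum_{n\ge1}\frac{m_n\tau^{-n}}n\le ct .$$
Completing a square shows that $q^nm_n^2\ge-\frac14m_n\tau^{-n}-\frac1{64}(q\tau^2)^{-n}$. Therefore
$$\sum_{n\ge2}\frac{q^nm_n^2}n\ge\frac14\Big(\frac m\tau-ct\Big)-\frac{Z(t)}{64},$$
where
$$Z(t)=\sum_{n\ge2}\frac{(q\tau^2)^{-n}}n=-\log\Big(1-\frac1{q\tau^2}\Big)-\frac1{q\tau^2}.$$
Together with (14) and Lemma 7, this gives $F(t,y)<0.0044$, where
$$F(t,y)=q\mu^2+\frac14\Big(\frac\mu\tau-ct\Big)-\frac{Z(t)}{64}+t^2\Gamma(y)-ct,$$
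with $\mu=0.16+0.24t+0.95y$ and $\tau=e^{ct}$. It remains to show that $F>0.005$ on $[0.05,0.334]\times[0,1]$.

**Four values of $t$.** Expanding in $y$, we have
$$F\ge F_0+F_1y+0.9y^2+t^2\Gamma(y),$$
with $F_0$ and $F_1$ as in the table below, rounded down. The lower bounds for $\Gamma$ in the last three rows come from the tangents to the convex function $\gamma$ at $1/15$, $0.15$ and $0.23$. The last column is obtained by minimizing the resulting quadratic over $y\ge0$.

| $t$ | $Z(t)\le$ | $F_0$ | $F_1$ | $\Gamma(y)\ge$ | $F(t,y)\ge$ |
|---|---|---|---|---|---|
| $0.05$ | $2.251$ | $0.0100$ | $0.55$ | $0$ | $0.0100$ |
| $0.15$ | $1.255$ | $-0.0144$ | $0.594$ | $1.09-26y$ | $0.0101$ |
| $0.25$ | $0.854$ | $-0.0474$ | $0.631$ | $0.924-11y$ | $0.0094$ |
| $0.334$ | $0.652$ | $-0.0767$ | $0.662$ | $0.775-6.77y$ | $0.0073$ |

**Interpolation.** Fix $y$. Since $Z$ is convex and $\mu\le1.2$,
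$$\frac{\partial^2F}{\partial t^2}\le2(0.24)^2+\frac{c\,(c\mu-0.48)}{4\tau}+2.2\le2.32 .$$
So on an interval of length $\ell$, the function $F(\cdot,y)$ is at least the smaller of its endpoint values minus $2.32\,\ell^2/8$. This gives
$$F\ge0.0094-0.0029\ \text{ on }[0.05,0.25],\qquad F\ge0.0073-0.0021\ \text{ on }[0.25,0.334].$$
Hence $F>0.005$ throughout, contradicting $F<0.0044$. This completes the proof of Theorem 1. ∎
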